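\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{icor}{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\newtheorem{idef}[icor]{Definition}
\newtheorem{question}[icor]{Question}

\numberwithin{equation}{section}
\newcommand{\Ft}{F^{\times}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\sminus}{\smallsetminus}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\frakm}{\mathfrak{m}}

\begin{document}

\title[A local--global principle for subgroups of finite index]{A local--global principle for subgroups of finite index in fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

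\begin{abstract}
Let $N$ be a subgroup of finite index in the multiplicative group of an infinite field. Known methods produce valuations from special restrictions on sums of two cosets of $N$. We show that every linear restriction on the cosets of $N$, of any length, comes from valuations and orderings: a finite system of conditions $\ell_i(x)\in c_iN$ is solvable as soon as it is solvable for the congruence closure of $N$. In particular, a subgroup of prime index either is open with respect to finitely many valuations and orderings, or realizes all finite patterns. We give applications to rational points on curves, to Milnor $K$-rings and to fields without the independence property.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be an infinite field and let $N$ be a subgroup of finite index in $\Ft$. The cosets of $N$ colour the non-zero elements of $F$, and one would like to know how this colouring interacts with addition. Two opposite effects are known. Ramsey theory forces many additive relations; for instance, $F=N-N$ (\cite{BS}, \cite{Tu}). Valuations and orderings forbid relations: if $N$ is open in the topology of a valuation, then a small perturbation of an element does not change its coset.

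The existing methods for detecting valuations reverse the second implication under special hypotheses. This is so for the method of rigid elements (\cite{Ware}, \cite{AEJ}), and for the method of graphs, which originated in \cite{Seg}, \cite{RS}, \cite{RSS}, \cite{Efr} and was axiomatized by Efrat, Rapinchuk and Segev \cite{ERS}. In each case one assumes that the equation $a+b=c$ has no solution in sufficiently many triples of cosets, and deduces that $N$ is open. Behind these results lies a general question: can a linear relation between cosets of $N$ fail for any reason other than valuations and orderings? We prove that it cannot, for every infinite field and every subgroup of finite index.

\subsection{The congruence closure}

Let $T$ be a finite set of non-trivial Krull valuations and orderings of $F$. The \emph{$T$-adic topology} is the supremum of the topologies defined by the members of $T$.

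\begin{idef}
A subgroup of finite index in $\Ft$ is a \emph{congruence subgroup} if it is $T$-adically open for some finite, possibly empty, set $T$. The \emph{congruence closure} $\Nb$ of $N$ is the smallest congruence subgroup containing $N$.
\end{idef}

The closure exists because congruence subgroups are closed under finite intersections. Our main result is the following.

\begin{thmA}
Let $F$ be an infinite field and let $N\subseteq\Ft$ be a subgroup of finite index. Let $\ell_1,\ldots,\ell_m\in F[X_1,\ldots,X_d]$ be pairwise non-proportional polynomials of degree one, and let $c_1,\ldots,c_m\in\Ft$. Then the system
\[
\ell_i(x)\in c_iN\qquad(i=1,\ldots,m)
\]
has a solution $x\in F^d$ if and only if the system
\[
\ell_i(x)\in c_i\Nb\qquad(i=1,\ldots,m)
\]
has one. Moreover, for every finite set $T$, the solutions of the first system are $T$-adically dense among the solutions of the second.
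\end{thmA}

The second system is a local problem. Indeed, the map $\Ft\to\Ft/\Nb$ is a finite sum of homomorphisms, each continuous for a single valuation or ordering (Lemma \ref{decomp}). Thus Theorem A is a Hasse principle together with weak approximation. It is deduced in \S\ref{sec free} from the following criterion, which is proved at the end of \S\ref{sec val}.

\begin{thmB}
Let $F$ be an infinite field. A subgroup $N\subseteq\Ft$ of finite index is a congruence subgroup if and only if there is a non-empty finite set $S\subseteq\Ft$ with the following property:
\begin{equation}\tag{$*$}
\text{if $x\in\Ft$ and $x+S$ lies in a single coset of $N$, then this coset is $xN$.}
\end{equation}
\end{thmB}

There are congruence subgroups for which the equation $a+b=c$ is solvable in every triple of cosets (Example \ref{ex four}). Their valuations are invisible to any method based on that equation, but are detected by Theorem B.

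\subsection{Applications}

The results of this subsection are proved in \S\ref{sec app}. We keep the assumptions on $F$ and $N$. The first consequence is a dichotomy.

\begin{icor}\label{dichotomy}
Exactly one of the following holds:
\begin{itemize}
\item[(i)] $N$ is contained in a proper congruence subgroup;
\item[(ii)] for all distinct $a_1,\ldots,a_m\in F$ and all $c_1,\ldots,c_m\in\Ft$ there is $x\in F$ with $x+a_i\in c_iN$ for every $i$.
\end{itemize}
\end{icor}

For example, let $F$ be countable and let $N$ be of index $2$ with $-1\in N$. Join $a,b\in F$ when $a-b\in N$. Then this Paley graph is the countable random graph, unless $N$ is open for finitely many valuations and orderings.

Next we obtain a Hasse principle for a class of curves of arbitrary genus.

\begin{thmC}
Let $n$ be prime to the characteristic of the infinite field $F$, and assume that $\Ft/(\Ft)^n$ is finite. Let $f_1,\ldots,f_k\in F[X]$ be products of linear factors over $F$, and assume that the curve
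\[
C\colon\quad y_j^n=f_j(x)\ne0\qquad(j=1,\ldots,k)
\]
is geometrically irreducible. If $C$ has a point in every real closure of $F$ and in every henselization of $F$ at a non-trivial valuation, then $C$ has a point in $F$.
\end{thmC}

The graphs of \cite{Efr} are defined through the relative Milnor $K$-groups $K_r^M(F)/N$. These turn out to depend only on the congruence closure.

\begin{icor}\label{milnor}
For $a,b\in\Ft$ one has $1\in aN+bN$ if and only if $1\in a\Nb+b\Nb$. The natural map $K_r^M(F)/N\to K_r^M(F)/\Nb$ is an isomorphism for all $r\ge2$.
\end{icor}

Finally, there is a consequence in model theory.

\begin{icor}\label{nip}
If the formula $x+y\in N$ does not have the independence property in $(F,N)$, then $N$ is a congruence subgroup. In particular, an infinite NIP field with $1<[\Ft:(\Ft)^n]<\infty$ for some $n$ carries a definable V-topology.
\end{icor}

\subsection{The method}

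We construct the valuations in Theorem B in three steps. Throughout we study the coset of a sum $x_1+\cdots+x_n$ of random elements of $F$.
\medskip

\noindent{\bf Step 1.} Polynomial recurrence, combined with a fractional linear substitution, shows that $(*)$ makes the colouring asymptotically invariant under translations on every line (\S\ref{sec inf}).
\medskip

\noindent{\bf Step 2.} Suppose that the distribution of $(x_1,\ldots,x_n)$ is invariant under dilation of each coordinate. The Hales--Jewett theorem shows that, with positive probability, at most $r$ of the summands determine the coset of the sum, where $r$ is independent of $n$ (\S\ref{sec stat}).
\medskip

\noindent{\bf Step 3.} We take a distribution for which $r$ summands are really needed, and split each summand into monomials. Each of the $r$ summands selects one monomial. These selections define $r$ valuations on an ultrapower of $F$ (\S\ref{sec val}).
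\medskip

Step 2 uses the amenability of $\Ft$. For this reason we do not treat the non-commutative division rings considered in \cite{ERS}, and we leave the following open.

\begin{question}
Does Theorem A have an analogue for normal subgroups of finite index in a finite-dimensional division algebra?
\end{question}

\subsection{Earlier work}

Bergelson and Shapiro \cite{BS} and Turnwald \cite{Tu} introduced Ramsey theory into the study of subgroups of finite index. Turnwald's Proposition \ref{turnwald} below produces patterns that lie in a single coset, and Theorem A determines all the patterns that occur. Im and Larsen \cite{IL} used the Hales--Jewett theorem to find points on split hyperelliptic curves over fields with finitely generated absolute Galois group. Theorem C also covers twisted curves, for which local obstructions can occur.

The analogue of Corollary \ref{dichotomy}(ii) for large finite fields follows from Weil's estimates (see \cite{BEH}). For $F=\qq$ and aperiodic characters, the work of Frantzikinakis and Host \cite{FH} gives equidistribution of the patterns, which is stronger than their existence. The rigidity and graph methods also give finer conclusions than ours when their hypotheses hold, such as openness for a single valuation.

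The problem of deriving a V-topology from a subgroup of finite index in an NIP field is studied by Dupont, Hasson and Kuhlmann \cite{DHK}. The idea of obtaining finitely many valuations from a bound on a weight appears in Johnson's work on dp-finite fields \cite{Jo}. The invariant $\kappa$ of \S\ref{sec stat}, and its estimate by disjoint active sets, are modelled on certificate complexity and block sensitivity of Boolean functions \cite{Ni}.

\section{Congruence subgroups}\label{sec cong}

From now on we write the finite group $A=\Ft/N$ additively, and let $\chi\colon\Ft\to A$ be the projection. We put $\chi(0)=\infty$, with the rule that $\infty$ plus anything is $\infty$. Then $\chi(xy)=\chi(x)+\chi(y)$ for all $x,y\in F$.

A \emph{V-topology} on $F$ is a non-discrete Hausdorff ring topology such that for every neighbourhood $U$ of $0$ there is a neighbourhood $V$ of $0$ for which $xy\in V$ implies $x\in U$ or $y\in U$. These are exactly the topologies defined by non-trivial valuations and by archimedean absolute values \cite[Theorem B.1]{EP}. The topology of an ordering is a V-topology. We use the word \emph{bounded} in its usual sense for valuations and absolute values. Thus the inverse of the complement of a neighbourhood of $0$ is bounded. The \emph{approximation theorem} says that finitely many non-empty open sets, taken from distinct V-topologies, have a common point \cite[\S4]{PZ}.

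\begin{lemma}\label{decomp}
Suppose that $N$ is open in the supremum of finitely many V-topologies. Then there are distinct V-topologies $\tau_1,\ldots,\tau_r$, with $r\ge0$, and non-zero $\tau_i$-continuous homomorphisms $\chi_i\colon\Ft\to A$, such that $\chi=\chi_1+\cdots+\chi_r$. Each $\tau_i$ is defined by a valuation or by an archimedean ordering. In particular, $N$ is a congruence subgroup.
\end{lemma}

\begin{proof}
By approximation, $\Ft$ is dense in the product $G$ of the groups $(\Ft,\tau)$, where $\tau$ runs over the given topologies. The closure $H$ of $N$ in $G$ is an open subgroup with $H\cap\Ft=N$ and $\Ft H=G$. So $\chi$ extends continuously to $G$. Restrict it to the factors and discard those on which it vanishes. If $\tau_i$ came from a dense embedding of $F$ in $\mathbb{C}$, then $\chi_i$ would extend continuously to the connected group $\mathbb{C}^\times$, and so would vanish.
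\end{proof}

In the rest of this section $N$ is a proper congruence subgroup, and $\tau_i,\chi_i$ are as in Lemma \ref{decomp}.

\begin{lemma}\label{bounded}
There is a finite set $S_1\subseteq\Ft$ such that
\[
W=\{w\in F\mid 1+sw\in N\text{ for all }s\in S_1\}
\]
is bounded for every $\tau_i$.
\end{lemma}

\begin{proof}
Choose distinct $a_1,\ldots,a_r\in\Ft$. We have $a_k(1+a_lw)-a_l(1+a_kw)=a_k-a_l$. So there are $\tau_j$-neighbourhoods $V_j$ of $0$ such that, for every $w$, at most one of the elements $1+a_lw$ lies in $V_j$. The set $B_j=\{1-t^{-1}\mid t\notin V_j\}$ is $\tau_j$-bounded. By approximation there are $u_i\in\Ft$ with $\chi_i(u_i)\ne0$ and
\[
1+(u_i-1)B_j\subseteq\ker\chi_j\qquad(j\ne i).
\]Let $S_1$ consist of all the $a_l$ and $u_ia_l$.

Fix $i$ and let $w\in W$. There is $l$ with $1+a_lw\notin V_j$ for all $j\ne i$. The element
\[
q=\frac{1+u_ia_lw}{1+a_lw}=1+(u_i-1)\Bigl(1-\frac1{1+a_lw}\Bigr)
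\]
lies in $N$ and in $\ker\chi_j$ for $j\ne i$. Hence $\chi_i(q)=0$. But $q$ tends to $u_i$ as $w$ tends to infinity for $\tau_i$, and $\chi_i(u_i)\neq0$. So $W$ is $\tau_i$-bounded.
\end{proof}

\begin{prop}\label{transfer}
Let $N$ be a proper congruence subgroup. Then
\begin{enumerate}
\item some finite set $S$ has property $(*)$;
\item each $\tau_i$ has a fundamental system of neighbourhoods of $0$ of the form $\{aU_i\mid a\in\Ft\}$, with $U_i$ definable with parameters in $(F,N)$;
\item if $(F',N')$ is elementarily equivalent to $(F,N)$, then $N'$ is a congruence subgroup.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S_1$ and $W$ be as in Lemma \ref{bounded}.
\medskip

\noindent(1):\quad Choose $\lambda\in\Ft$, large for all $\tau_i$, such that $1-\lambda^{-1}W\subseteq N$ and $0\notin1+\lambda S_1$. Put $S=\{1\}\cup(1+\lambda S_1)$. If $x+S$ lies in a single coset, then $\lambda/(x+1)\in W$. Hence $x/(x+1)=1-1/(x+1)\in N$.
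\medskip

\noindent(2):\quad Choose $\tau_j$-open sets $V_j\ni0$ with $\bigcap_jV_j\subseteq W$. By approximation there is $c\in\Ft$ such that $-c\in V_j$ for $j\ne i$, and $c+W$ misses a $\tau_i$-neighbourhood of $0$. The definable set
\[
U_i=\{w/(c+w')\mid w,w'\in W\}
\]
is $\tau_i$-bounded. It suffices to show that it contains $c^{-1}V_i$. Let $cx\in V_i$. Choose $u\ne0$ close to $c$ for $\tau_i$ and close to $0$ for the other $\tau_j$. Then $ux$ and $u-c$ lie in $\bigcap_jV_j$, so $x=ux/(c+(u-c))\in U_i$.
\medskip

\noindent(3):\quad Consider the following statement: there are parameters for which each family $\{aU_i\mid a\ne0\}$ is a fundamental system of neighbourhoods of $0$ for a V-topology, and $1+\bigcap_iaU_i\subseteq N$ for some $a\ne0$. This is a first-order sentence, and it holds in $(F,N)$ by (2). So it holds in $(F',N')$, and Lemma \ref{decomp} applies.
\end{proof}

\section{Free classes}\label{sec free}

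In this section $N$ is again an arbitrary subgroup of finite index. Our aim is to deduce Theorem A from Theorem B. We need the following result of Turnwald.

\begin{prop}[\cite{Tu}, Proposition 1.3]\label{turnwald}
For any $a_1,\ldots,a_m\in\Ft$ there is $\eps\in\Ft$ with $1+a_i\eps\in N$ for all $i$.
\end{prop}

\begin{Def}
A class $b\in A$ is \emph{free} if for every finite set $S\subseteq\Ft$ there is $x\in\Ft$ such that $\chi(x+s)=\chi(x)-b$ for all $s\in S$. We let $B$ be the set of free classes.
\end{Def}

Taking $x=\eps^{-1}$ in Proposition \ref{turnwald} shows that $0\in B$.

\begin{lemma}\label{combine}
Let $a_1,\ldots,a_m\in\Ft$ be distinct and let $b_1,\ldots,b_m\in B$. Then there is $\eps\in\Ft$ with $\chi(1+a_i\eps)=b_i$ for all $i$.
\end{lemma}

\begin{proof}
Suppose first that $b_i=0$ for all $i\ne k$. Apply the definition to $b_k$ and $S=\{-a_k\}\cup\{a_i-a_k\mid i\ne k\}$. Then $\eps=1/(x-a_k)$ works, since $1+a_i\eps=(x+a_i-a_k)/(x-a_k)$.

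In general, suppose that all $1+a_i\eps$ are non-zero. The elements $a_i'=a_i/(1+a_i\eps)$ are distinct and non-zero, and
\[
1+a_i(\eps+\eps')=(1+a_i\eps)(1+a_i'\eps').
\]
By the first case we can therefore add a free class to any one of the values $\chi(1+a_i\eps)$ without changing the others. Start with $\eps=0$ and do this for each $i$ in turn. The result is non-zero unless all $b_i$ vanish, and that case has been treated.
\end{proof}

\begin{lemma}\label{free subgroup}
The set $B$ is a subgroup of $A$. Its preimage $N'$ in $\Ft$ satisfies $(*)$ for some finite set $S$.
\end{lemma}

\begin{proof}
Let $S\subseteq\Ft$ be finite, and suppose that $x+s\ne0$ for all $s\in S\cup\{0\}$. Apply Lemma \ref{combine} to the elements $1/(x+s)$. It shows that, by replacing $x$ with a suitable $x+\eps$, we can add arbitrary free classes to the values $\chi(x+s)$, $s\in S\cup\{0\}$.

It follows first that $B+B\subseteq B$, so $B$ is a subgroup. It follows next that if $b+B$ is free for $N'$, then $b$ is free for $N$. So no non-zero class of $\Ft/N'$ is free. For each such class choose a finite set showing that it is not free. The union of these sets and $\{1\}$ has property $(*)$ for $N'$.
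\end{proof}

\begin{proof}[Proof of Theorem A, assuming Theorem B]
By Lemma \ref{free subgroup} and Theorem B, the preimage of $B$ is a congruence subgroup. Hence $\Nb/N\subseteq B$.

We first show that in Lemma \ref{combine} one can take $\eps$ arbitrarily small in a given $T$-adic topology. Let $\tau_1,\ldots,\tau_r$ be the topologies defined by $T$, and let $U_j$ be a $\tau_j$-neighbourhood of $0$. The set $D_j=\{0\}\cup(F\sminus U_j)^{-1}$ is $\tau_j$-bounded. Choose $t_0=0,t_1,\ldots,t_r\in F$ such that their differences lie in none of the sets $D_j-D_j$, and such that the sets $t_k+\{0,a_1,\ldots,a_m\}$ are pairwise disjoint. Lemma \ref{combine}, applied to the non-zero elements of these sets, gives $\eps_0$ such that $y=\eps_0^{-1}$ satisfies
\[
\chi(y+t_k)=\chi(y),\qquad\chi(y+t_k+a_i)=\chi(y)+b_i
\]
for all $k$ and $i$. Each $D_j$ contains at most one of the $r+1$ elements $y+t_k$. So for some $k$ the element $\eps=1/(y+t_k)$ lies in $\bigcap_jU_j$, and it has the required values.

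Now let $x$ solve the second system of Theorem A, and let $\ell_i^0$ be the linear part of $\ell_i$. The linear forms $\ell_i^0/\ell_i(x)$ are non-zero. They are distinct, because the $\ell_i$ are pairwise non-proportional. So there is $u\in F^d$ for which the elements $a_i=\ell_i^0(u)/\ell_i(x)$ are distinct and non-zero. We have
\[
\ell_i(x+\eps u)=\ell_i(x)(1+a_i\eps),
\]
and the classes $b_i=\chi(c_i/\ell_i(x))$ lie in $\Nb/N\subseteq B$. Thus $x+\eps u$ solves the first system for arbitrarily small $\eps$. The converse implication is trivial.
\end{proof}

\section{The colouring at infinity}\label{sec inf}

Throughout \S\S\ref{sec inf}--\ref{sec val} we assume that $F$ is \emph{countable}, that $N\ne\Ft$, and that $S$ has property $(*)$. Enlarging $S$ preserves $(*)$, so we may assume that $S$ contains $1$ and an element outside $N$.

\begin{Def}
For $z,u\in F$ we say that $z$ \emph{absorbs} $u$ if $\chi(z+su)=\chi(z)$ for all $s\in S$.
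\end{Def}

\begin{lemma}\label{absorb}
If $\chi(z+su)$ takes the same value for all $s\in S$, then $z$ absorbs $u$.
\end{lemma}

\begin{proof}
We may assume that $u\ne0$. The common value is not $\infty$, as $|S|\ge2$. Also $z\ne0$, as $\chi$ is not constant on $S$. Now apply $(*)$ to $z/u$.
\end{proof}

A \emph{mean} on a set $\Omega$ is a finitely additive probability measure $P$ defined on all subsets of $\Omega$. A \emph{random element} is a function $\Omega\to F$, and a \emph{random vector} is a finite family of random elements. A statement holds \emph{almost surely} (a.s.) if it fails on a set of probability zero. We shall only discard finitely many such sets at a time. Given means $P_1$ and $P_2$ on $\Omega_1$ and $\Omega_2$, we define a mean on $\Omega_1\times\Omega_2$ by
\[
(P_1\otimes P_2)(E)=\int P_2\{\omega_2\mid(\omega_1,\omega_2)\in E\}\,dP_1(\omega_1).
\]
This product is associative, but the order of the factors matters.

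The group of maps $\lambda\mapsto a\lambda+b$, $a\ne0$, is solvable and hence amenable. We fix a mean $M$ on $F$ which is invariant under this group. Finite sets have $M$-measure zero.

A set $R\subseteq F$ is \emph{syndetic} if finitely many additive translates of $R$ cover $F$. We use the polynomial Szemer\'edi theorem of Bergelson, Leibman and McCutcheon in the following form.

\begin{thm}[\cite{BLM}]\label{blm}
Let the additive group of a countable field $F$ act by measure preserving maps $\sigma_a$ on a countably additive probability space with measure $\rho$. Let $\rho(U)>0$, and let $Q_1,\ldots,Q_k\in F[X]$ have zero constant term. Then the set of $x\in F$ with $\rho\bigl(\bigcap_i\sigma_{Q_i(x)}^{-1}U\bigr)>0$ is syndetic.
\end{thm}

\begin{prop}\label{flat}
Let $z,u$ be random elements on $(\Omega,P)$ and let $t\in F$. Then
\[
\chi(z+(\lambda+t)u)=\chi(z+\lambda u)
\]
almost surely on $(F\times\Omega,\,M\otimes P)$, where $\lambda$ is the first coordinate.
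\end{prop}

\begin{proof}
Consider the compact space of all functions $p\colon F\to A\cup\{\infty\}$, with the shifts $(\sigma_bp)(a)=p(a+b)$. For a clopen set $U$ let $\rho(U)$ be the probability that the function $a\mapsto\chi(z+(\lambda+a)u)$ lies in $U$. By compactness $\rho$ extends to a Borel probability measure. It is shift invariant, because $M$ is translation invariant. If the proposition fails, there are $c\ne c'$ such that
\[
U=\{p\mid p(0)=c,\ p(t)=c'\}
\]
has positive measure.

Put $S_0=S\cup\{0\}$, and define polynomials
\[
\Pi(X)=t\prod_{s\in S}s^{-1}\prod_{s\in S_0}(X+s),\qquad Q_s(X)=\frac{\Pi(X)}{X+s}\quad(s\in S_0).
\]
Then $Q_0(0)=t$, and $Q_s(0)=0$ for $s\in S$. Apply Theorem \ref{blm} to $Q_0-t$ and the $Q_s$, $s\in S$. We obtain a syndetic set $R$ such that, for $x\in R$, the clopen set
\begin{equation}\label{cyl}
\{p\mid p(Q_0(x))=c',\ \ p(Q_s(x))=c\text{ for all }s\in S\}
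\end{equation}
has positive measure.

Write $F=R+E$ with $E$ finite. By Proposition \ref{turnwald} there is $y\in\Ft$ with $y-E+S_0\subseteq yN$. Some $x\in y-E$ lies in $R$, and for this $x$ we have $\chi(x+s)=\chi(y)$ for all $s\in S_0$.

Since \eqref{cyl} has positive measure, it contains a function $a\mapsto\chi(z'+au')$ with $z',u'\in F$. For $s\in S_0$ we have
\[
(x+s)\bigl(z'+Q_s(x)u'\bigr)=\bigl(xz'+\Pi(x)u'\bigr)+sz'.
\]
The value of $\chi$ on the left side is $\chi(y)+c$ for $s\in S$, and $\chi(y)+c'$ for $s=0$. This contradicts Lemma \ref{absorb}.
\end{proof}

Let $x=(x_i)_{i\in I}$ be a random vector on $(\Omega,P)$, with $I$ totally ordered. Give $F^I\times\Omega$ the mean $M\otimes\cdots\otimes M\otimes P$, with the factors $M$ in the order of $I$, and let $\lambda_i$ be the coordinates on $F^I$. We call $(\lambda_ix_i)_{i\in I}$ the \emph{dilation} of $x$.

\begin{lemma}\label{triangular}
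In this situation let $J\subseteq I$. Let $z$ be a random element on $F^I\times\Omega$ which does not depend on the $\lambda_j$ with $j\in J$. For $j\in J$ let $b_j$ be an $F$-valued function of the $\lambda_i$ with $i<j$. Put
\[
u=\sum_{j\in J}\lambda_jx_j,\qquad z'=z+\sum_{j\in J}b_jx_j.
\]
Then almost surely the following holds: if $z$ absorbs $u$, then $z'$ absorbs $u$ and $\chi(z')=\chi(z)$.
\end{lemma}

\begin{proof}
By Lemma \ref{absorb} it suffices to show that $\chi(z'+su)=\chi(z+su)$ a.s.\ for each $s\in S$. Add the terms $b_jx_j$ to $z+su$ one at a time, in increasing order of $j$. At step $j$ fix the values of the $\lambda_i$ with $i<j$. Then $b_j$ and the coefficients added earlier are constants. So the two elements to be compared have the form
\[
z''+\lambda_j(sx_j)\qquad\text{and}\qquad z''+(\lambda_j+b_j/s)(sx_j),
\]
where $z''$ and $x_j$ depend only on the coordinates that follow $\lambda_j$. By Proposition \ref{flat} they have the same image under $\chi$ almost surely.
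\end{proof}

\section{Stationary vectors}\label{sec stat}

For $x\in F^I$ and $J\subseteq I$ write $x_J=\sum_{j\in J}x_j$. We call $J$ \emph{inert} at $x$ if $x_{I\sminus J}$ absorbs $x_J$, and \emph{active} otherwise. The empty set is inert. Put
\[
\kappa(x)=\min\{\,|K|\ \mid\ K\subseteq I\text{ and }I\sminus K\text{ is inert at }x\,\}.
\]
A random vector $(x_i)$ is \emph{stationary} if $(c_ix_i)$ has the same distribution as $(x_i)$ for all $c\in(\Ft)^I$. The dilation of any random vector is stationary. In this section we prove:

\begin{thm}\label{kappa}
There is an integer $r_0$ such that every stationary random vector $x$, of any length, satisfies $\kappa(x)\le r_0$ with positive probability.
\end{thm}

The first lemma says that, for a stationary vector, absorbing a sum implies absorbing all combinations of its terms.

\begin{lemma}\label{gap}
Let $x$ be stationary, let $J\subseteq I$, and fix $a\in F^{I\sminus J}$ and $b\in F^J$. Put $z=\sum_{i\notin J}a_ix_i$. Then almost surely the following holds: if $z$ absorbs $x_J$, then $\chi\bigl(z+\sum_{j\in J}b_jx_j\bigr)=\chi(z)$.
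\end{lemma}

\begin{proof}
For a finite set $E\subseteq F^J$ let $D_E$ be the event that $\chi(z+\sum e_jx_j)\ne\chi(z)$ for some $e\in E$. For $\lambda\in F^J$ let $C_\lambda$ be the event that $z$ absorbs $\sum\lambda_jx_j$. We must show that $P(C_1\cap D_{\{b\}})=0$, where $1=(1,\ldots,1)$.

Let $\eta>0$, and choose $E$ with $P(D_E)>\sup_{E'}P(D_{E'})-\eta$. Then $P(D_{\{e\}}\sminus D_E)<\eta$ for every $e\in F^J$. Apply Lemma \ref{triangular} to the vector $(x_j)_{j\in J}$, once for each element of $E$. It shows that the function $\lambda\mapsto P(C_\lambda\cap D_E)$ has integral zero for $M\otimes\cdots\otimes M$. So $P(C_\lambda\cap D_E)<\eta$ for some $\lambda\in(\Ft)^J$. By stationarity,
\[
P(C_1\cap D_{\{b\}})=P(C_\lambda\cap D_{\{\lambda b\}})<2\eta.\qedhere
\]
\end{proof}

\begin{lemma}\label{helly}
Let $x$ be stationary. Then almost surely
\begin{enumerate}
\item every subset of an inert set is inert;
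\item every active set contains an active set with fewer than $|S|$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
(1):\quad Let $J'\subseteq J$ with $J$ inert. By Lemma \ref{gap}, $\chi(x_{I\sminus J'}+sx_{J'})=\chi(x_{I\sminus J})$ for all $s\in S\cup\{0\}$.
\medskip

\noindent(2):\quad Let $|J|\ge|S|$, and suppose that all proper subsets of $J$ are inert. We show that $J$ is inert. Choose $c\in(\Ft)^J$ such that every $s\in S$ equals $c_j^{-1}$ for some $j$. Put $z=x_{I\sminus J}$ and $u=\sum_{j\in J}c_jx_j$.

Given $s\in S$, take $j$ with $sc_j=1$. The element $z+su$ is the sum of $z+x_j$ and a combination of the $x_i$ with $i\in J\sminus\{j\}$. The same is true of $x_I$. As $J\sminus\{j\}$ is inert, Lemma \ref{gap} gives $\chi(z+su)=\chi(x_I)$. So $z$ absorbs $u$, by Lemma \ref{absorb}. Now apply Lemma \ref{gap} to the stationary vector obtained from $x$ by multiplying $x_j$ by $c_j$ for $j\in J$. It gives $\chi(z+sx_J)=\chi(z)$ for all $s\in S$.
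\end{proof}

\begin{proof}[Proof of Theorem \ref{kappa}]
By the Hales--Jewett theorem \cite{HJ} there is $H$ with the following property. For every colouring of $S^H$ by $|A|+1$ colours there are a word and a non-empty set $V$ of positions, such that the $|S|$ words obtained by putting one and the same letter in all positions of $V$ have the same colour. Choose $q$ with
\[
H\bigl(1-H^{-|S|}\bigr)^q<|S|^{-H},
\]
and put $r_0=q|S|$.

Suppose that $x$ is stationary and that $\kappa(x)>r_0$ almost surely. Take a maximal family of pairwise disjoint active sets, each with fewer than $|S|$ elements. By Lemma \ref{helly}(2) the complement of their union is inert. So almost surely the family has at least $q$ members.

For a map $f\colon I\to\{1,\ldots,H\}$, call a vector \emph{$f$-degenerate} if one of the $H$ fibres of $f$ is inert at it. If $f$ is chosen uniformly at random, then a given fibre contains a given member of the family with probability at least $H^{-|S|}$. For different members these events are independent. So by Lemma \ref{helly}(1), almost surely the proportion of maps $f$ for which $x$ is $f$-degenerate is at most $H(1-H^{-|S|})^q$. Hence we can fix $f$ such that $x$ is $f$-degenerate with probability less than $|S|^{-H}$.

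For $w\in S^H$ put $x^w=(w_{f(i)}x_i)_{i\in I}$. Each of these $|S|^H$ vectors has the same distribution as $x$. So there is a sample point at which no $x^w$ is $f$-degenerate, and at which Lemma \ref{helly}(1) holds for all $x^w$. At this point colour $w$ by $\chi\bigl(\sum_iw_{f(i)}x_i\bigr)$. Take a word $w$ and a set $V$ as above, with the letter $1$ in the positions of $V$. By Lemma \ref{absorb}, $f^{-1}(V)$ is inert at $x^w$. So is every fibre of $f$ contained in it, a contradiction.
\end{proof}

\section{The construction of the valuations}\label{sec val}

Let $r$ be the least integer such that $\kappa\le r$ holds with positive probability for every stationary vector. It exists by Theorem \ref{kappa}. The dilation of the constant vector $(1)$ has $\kappa=1$ a.s., so $r\ge1$. By minimality there is a stationary vector $x=(x_1,\ldots,x_n)$, on a space $(\Omega,P)$, such that
\begin{equation}\label{extremal}
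\kappa(c_1x_1,\ldots,c_nx_n)\ge r\quad\text{a.s.,}\qquad\text{for every }c\in(\Ft)^n.
\end{equation}
We fix this vector. For $t\in F$ put
\[
\delta(t)=\sum_{k=1}^nP\Bigl[\chi\Bigl(\sum_ix_i+tx_k\Bigr)\ne\chi\Bigl(\sum_ix_i\Bigr)\Bigr].
\]
By stationarity, for every $c\in(\Ft)^n$ and every $k$,
\begin{equation}\label{delta}
P\Bigl[\chi\Bigl(\sum_ic_ix_i+tc_kx_k\Bigr)\ne\chi\Bigl(\sum_ic_ix_i\Bigr)\Bigr]\le\delta(t).
\end{equation}
Also by stationarity, the $k$th summand of $\delta(a/\lambda)$ is the probability that $\chi(z+(\lambda+a)x_k)\ne\chi(z+\lambda x_k)$, where $z=\sum_{i\ne k}x_i$. So Proposition \ref{flat} shows that the function $\lambda\mapsto\delta(a/\lambda)$ has $M$-integral zero for every $a\in F$. Since $F$ is countable, there is a sequence $e_\nu\in\Ft$ such that
\begin{equation}\label{small}
\lim_{\nu\to\infty}\delta(ae_\nu)=0\qquad\text{for every }a\in F.
\end{equation}

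Let $\mathcal U$ be a non-principal ultrafilter on $\mathbb N$, and let $(F_1,N_1)$ be the corresponding ultrapower of $(F,N)$. Let $\eps\in F_1^\times$ be the class of $(e_\nu)$, and put
\[
Y_\infty=\{y\in F_1^\times\mid1+y^{-1}\notin N_1\}.
\]

\begin{prop}\label{cover}
Every finite set $Y\subseteq Y_\infty$ is a union of $r$ subsets $Y'$, possibly empty, each of which satisfies $1\notin\eps F[\eps,Y']$.
\end{prop}

\begin{proof}
Choose $D\ge1$ with the following property. Whenever $Y'\subseteq Y$ and $1\in\eps F[\eps,Y']$, the element $1$ is an $F$-linear combination of monomials in $\eps$ and $Y'$ which are divisible by $\eps$ and have all exponents at most $D$. Let $L$ be the set of formal monomials in $\eps$ and $Y$ with all exponents at most $D$. Distinct monomials are kept distinct even if they have the same value in $F_1$.

Put $I=\{1,\ldots,n\}\times L$. Order $I$ so that $(k,\alpha)<(k,\beta)$ in each of the following cases:
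\begin{itemize}
\item[(a)] the exponent of $\eps$ is larger in $\beta$ than in $\alpha$;
\item[(b)] $\beta=\alpha/y$ for some $y\in Y$.
\end{itemize}
For instance, order first by the exponent of $\eps$ and then by decreasing degree in $Y$.

Represent $\eps$ by $(e_\nu)$, and each $y\in Y$ by a sequence in $\Ft$. Regard $\mathcal U$ as a mean on $\mathbb N$. Then $(\alpha x_k)_{(k,\alpha)\in I}$ is a random vector on $(\mathbb N\times\Omega,\,\mathcal U\otimes P)$, and identities in $F_1$ hold almost surely. Let
\[
\xi_{k,\alpha}=\lambda_{k,\alpha}\,\alpha\,x_k
\]
be its dilation, defined on $F^I\times\mathbb N\times\Omega$. The integration over $\Omega$ is performed first, so \eqref{extremal} gives:
\begin{itemize}
\item[($\dagger$)] if $c_1,\ldots,c_n$ depend only on $(\lambda,\nu)$ and are a.s.\ non-zero, then $\kappa(c_1x_1,\ldots,c_nx_n)\ge r$ almost surely.
\end{itemize}

The vector $\xi$ is stationary. By the definition of $r$ there is a set $K\subseteq I$, with $|K|\le r$, such that the event
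\[
C=\bigl[\,\xi_K\text{ absorbs }\xi_{I\sminus K}\,\bigr]
\]
has positive probability. Let $K_0\subseteq\{1,\ldots,n\}$ be the projection of $K$, and put
\[
z=\xi_K,\qquad u=\sum_{k\notin K_0}\xi_{k,1},
\]
where $1\in L$ is the trivial monomial.
\medskip

\noindent{\it Claim 1. We have $|K_0|=|K|=r$.}
\smallskip

For $k\in K_0$ let $c_k$ be the sum of the $\lambda_{k,\alpha}\alpha$ with $(k,\alpha)\in K$. For $k\notin K_0$ let $c_k=\lambda_{k,1}$. Each $c_k$ is a.s.\ non-zero: once the earlier coordinates are fixed, it vanishes in $F_1$ for at most one value of the last $\lambda_{k,\alpha}$ that occurs in it. By Lemma \ref{gap}, $z$ absorbs $u$ a.s.\ on $C$, and then $\kappa(c_1x_1,\ldots,c_nx_n)\le|K_0|$. So $|K_0|\ge r$ by ($\dagger$), which proves the claim.
\medskip

Thus $K=\{(k,\alpha_k)\mid k\in K_0\}$ for certain monomials $\alpha_k$. Put $z_k=z-\xi_{k,\alpha_k}$. This is a sum of $r-1$ terms, so ($\dagger$) also gives:
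\begin{itemize}
\item[($\ddagger$)] if $k\in K_0$ and $\beta\in L$, then almost surely $z_k$ does not absorb $\xi_{k,\beta}+u$.
\end{itemize}
\medskip

\noindent{\it Claim 2. No $\alpha_k$ is divisible by $\eps$.}
\smallskip

Suppose that $\alpha_k=\eps\beta$ with $\beta\in L$, and let $s\in S$. By Lemma \ref{gap}, a.s.\ on $C$ we have
\[
\chi\bigl(z+s(\xi_{k,\beta}+u)\bigr)=\chi(z).
\]
Now $z=z_k+ae_\nu\cdot s\xi_{k,\beta}$, where $a=\lambda_{k,\alpha_k}/(s\lambda_{k,\beta})$. Fix $\lambda\in(\Ft)^I$; then $a$ is a fixed element of $F$. By \eqref{delta}, for each $\nu$ the probability that
\[
\chi\bigl(z+s(\xi_{k,\beta}+u)\bigr)\ne\chi\bigl(z_k+s(\xi_{k,\beta}+u)\bigr)
\]
is at most $\delta(ae_\nu)$. This tends to $0$ by \eqref{small}. Hence, a.s.\ on $C$, the value $\chi(z_k+s(\xi_{k,\beta}+u))$ is independent of $s\in S$. By Lemma \ref{absorb} this contradicts ($\ddagger$).
\medskip

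For $k\in K_0$ let $Y_k$ be the set of $y\in Y$ which do not occur in $\alpha_k$.
\medskip

\noindent{\it Claim 3. We have $1\notin\eps F[\eps,Y_k]$.}
\smallskip

Suppose otherwise, and multiply a relation with exponents at most $D$ by $\alpha_k$. Neither $\eps$ nor any element of $Y_k$ occurs in $\alpha_k$. So we obtain an identity $\alpha_k=\sum_\beta\gamma_\beta\beta$ in $F_1$, where $\gamma_\beta\in F$ and $\beta$ runs over the monomials in $L$ divisible by $\eps$. By (a), the corresponding indices $(k,\beta)$ come after $(k,\alpha_k)$.

Apply Lemma \ref{triangular} with $J=I\sminus K$ and $b_{k,\beta}=-\gamma_\beta\lambda_{k,\alpha_k}$, all other coefficients being zero. Then $z'=z_k$ almost surely. So $z_k$ absorbs $\xi_{I\sminus K}$ a.s.\ on $C$. By Lemma \ref{gap} it then absorbs $\xi_{k,\beta}+u$ for any $\beta\ne\alpha_k$. This contradicts ($\ddagger$).
\medskip

\noindent{\it Claim 4. The sets $Y_k$, $k\in K_0$, cover $Y$.}
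\smallskip

Suppose that $y\in Y$ occurs in every $\alpha_k$. By (b), the index $(k,\alpha_k/y)$ comes after $(k,\alpha_k)$. Apply Lemma \ref{triangular} with $J=I\sminus K$ and $b_{k,\alpha_k/y}=\lambda_{k,\alpha_k}$ for $k\in K_0$, all other coefficients being zero. Then $z'=z(1+y^{-1})$, so
\[
\chi\bigl(z(1+y^{-1})\bigr)=\chi(z)\qquad\text{a.s.\ on }C.
\]
Since $y\in Y_\infty$, it follows that $z=0$ a.s.\ on $C$. By Lemma \ref{gap}, all $\xi_{k,\alpha}$ with $(k,\alpha)\notin K$ then vanish a.s.\ on $C$. As $|L|\ge2$, this forces $x=0$ and $\kappa(x)=0$, contrary to ($\dagger$).
\medskip

Claims 1, 3 and 4 prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem B]
The case $N=\Ft$ is trivial, so let $N$ be proper. The necessity of $(*)$ is Proposition \ref{transfer}(1). For the converse, replace $(F,N)$ by a countable elementary substructure containing $S$. By Proposition \ref{transfer}(3) it suffices to show that $N_1$ is a congruence subgroup of $F_1^\times$.

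A relation $1\in\eps F[\eps,Y]$ involves only finitely many elements of $Y$. So Proposition \ref{cover} and the compactness of $\{1,\ldots,r\}^{Y_\infty}$ give a partition $Y_\infty=Y_1\cup\cdots\cup Y_r$ with $1\notin\eps F[\eps,Y_k]$ for all $k$. By Chevalley's theorem \cite[Theorem 3.1.1]{EP} there are valuation rings $\mathcal O_k$ of $F_1$, with maximal ideals $\frakm_k$, such that
\[
F[\eps,Y_k]\subseteq\mathcal O_k,\qquad\eps\in\frakm_k.
\]
The corresponding valuations are non-trivial, since $\eps\ne0$. If $t\in\bigcap_k\frakm_k$ is non-zero, then $t^{-1}$ lies in no $\mathcal O_k$. Hence $t^{-1}\notin Y_\infty$, that is, $1+t\in N_1$. Thus $1+\bigcap_k\frakm_k\subseteq N_1$, and $N_1$ is a congruence subgroup.
\end{proof}

This also completes the proof of Theorem A.

\section{Proofs of the applications}\label{sec app}

In this section $F$ is any infinite field.

\begin{proof}[Proof of Corollary \ref{dichotomy}]
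If $\Nb=\Ft$, then (ii) follows from Theorem A. Otherwise let $S$ have property $(*)$ for $\Nb$, and let $c\notin\Nb$. There is no $x\in cN$ with $x+S\subseteq N$, so (ii) fails.
\end{proof}

\begin{proof}[Proof of Theorem C]
Put $N=(\Ft)^n$, and write $f_j=c_j\prod_{i=1}^m(X-a_i)^{e_{ij}}$ with distinct $a_i\in F$. By Lemma \ref{decomp}, the projection $\Ft\to\Ft/\Nb$ is a finite sum of homomorphisms $\chi_\tau$, continuous for distinct V-topologies $\tau$. Their target is killed by $n$.

We claim that for each $\tau$ there is $x_\tau\in F$ with $\chi_\tau(f_j(x_\tau))=0$ for all $j$. Suppose first that $\tau$ is defined by an archimedean ordering or by a valuation of rank one. Then $F$ is dense in the corresponding real closure or henselization $F'$, and $\chi_\tau$ extends continuously to $F'^{\times}$. We take for $x_\tau$ an approximation to the $x$-coordinate of a point of $C(F')$.

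In the remaining case $\tau$ is defined by a valuation $v$ with $1+\frakm_v\subseteq\ker\chi_\tau$; see \cite[Proposition 2.3.5]{EP}. The henselization $F'$ is an immediate extension. So $\chi_\tau$ extends to a homomorphism on $F'^\times$ which is trivial on the principal units. Let $x$ be the $x$-coordinate of a point of $C(F')$, and choose $l$ with $v(x-a_l)$ maximal. Since the extension is immediate, there is $x_\tau\in F$ with $v(x_\tau-x)>v(x-a_l)$. Then $\chi_\tau(x_\tau-a_i)=\chi_\tau(x-a_i)$ for all $i$, and the claim follows.

By approximation there is $x\in F$ with $f_j(x)\in\Nb$ for all $j$. Since $C$ is geometrically irreducible, Kummer theory shows that the matrix $(e_{ij})$ defines an injection $(\zz/n)^k\to(\zz/n)^m$. Such an injection splits. Hence there are $b_1,\ldots,b_m\in\Nb$ with $f_j(x)\prod_ib_i^{e_{ij}}\in N$ for all $j$. Theorem A gives $x'\in F$ with $x'-a_i\in(x-a_i)b_iN$ for all $i$. Then every $f_j(x')$ lies in $(\Ft)^n$.
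\end{proof}

\begin{proof}[Proof of Corollary \ref{milnor}]
The first assertion is Theorem A for the polynomials $X$ and $1-X$. Recall that $K_r^M(F)/N$ is the quotient of $(\Ft/N)^{\otimes r}$ by the \emph{Steinberg elements}, that is, the tensors $a_1N\otimes\cdots\otimes a_rN$ with $1\in a_iN+a_jN$ for some $i<j$. By the first assertion, every lift of a Steinberg element for $\Nb$ is a Steinberg element for $N$. So it remains to show that a tensor with one entry $u\in\Nb$ vanishes in $K_r^M(F)/N$.

Let $bN$ be another entry, represented by $b\ne1$, and put $a=1-b$. Then $1\in aN+bN$, and hence also $1\in auN+bN$. Replacing the entry $u$ by $au$ and by $a$ therefore gives two Steinberg elements. Their difference is the given tensor.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nip}]
Suppose that $b\in\Nb\sminus N$, and let $m\ge1$. By Proposition \ref{turnwald} there are distinct $a_1,\ldots,a_m$ with $1+a_i\in N$. For any choice of $c_i\in\{1,b\}$, the system $x+a_i\in c_i\Nb$ has the solution $x=1$. So the system $x+a_i\in c_iN$ is solvable, by Theorem A. Thus the formula $x+y\in N$ shatters $\{a_1,\ldots,a_m\}$, and it has the independence property. For the last assertion take $N=(\Ft)^n$ and apply Proposition \ref{transfer}(2).
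\end{proof}

\section{Examples}

\begin{example}[A valuation which three-term relations do not see]\label{ex four}
Let $F=\mathbb F_q((t))$, let $n\ge2$ divide $q-1$, and let $N$ consist of the series whose leading coefficient is an $n$th power. If $q$ is large compared with $n$, then by Weil's estimates every equation $\alpha x^n+\beta y^n=\gamma$ with $\alpha,\beta,\gamma\in\mathbb F_q^\times$ has a solution with $xy\ne0$. Hence $aN+bN\supseteq\Ft$ for all $a,b\in\Ft$. In particular, if $-1\in N$, every V-graph on $\Ft/N$ in the sense of \cite{ERS} is complete.

Nevertheless $(*)$ holds for $S=\{1,g,t\}$, where $g\in\mathbb F_q^\times$ is not an $n$th power. Indeed, let $v$ be the $t$-adic valuation. If $v(x)>0$, then $x+1$ and $x+g$ lie in different cosets. If $v(x)\le0$, then $x+t\in xN$.
\end{example}

\begin{example}[Subgroups of $\qq^\times$]\label{ex Q}
Let $\mathcal P$ be a set of primes, and let $N_{\mathcal P}$ consist of the $x\in\qq^\times$ for which $\sum_{p\in\mathcal P}v_p(x)$ is even. If $N_{\mathcal P}$ is a congruence subgroup, then it contains all positive rationals that are congruent to $1$ modulo some fixed integer. By Dirichlet's theorem this fails when $\mathcal P$ consists of all primes, and also when $\mathcal P$ is infinite and of density zero. In these cases $\overline{N_{\mathcal P}}=\qq^\times$, and all finite patterns occur, however sparse $\mathcal P$ may be. When $\mathcal P$ is finite and non-empty, $N_{\mathcal P}$ is a proper congruence subgroup, and some pattern is missing.
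\end{example}

\begin{example}[The hypotheses of Theorem A are needed]
Let $\mathcal P$ be an infinite set, of density zero, of primes congruent to $3$ modulo $4$. Then $\overline{N_{\mathcal P}}=\qq^\times$, but $x^2+1\in N_{\mathcal P}$ for all $x\in\qq$. So the $\ell_i$ cannot be replaced by irreducible polynomials of higher degree.

Next let $N=(\qq^\times)^2$, which has infinite index. The conditions
\[
y,\ x,\ x+y,\ x+2y,\ x+3y\in N
\]
have no solution, since there is no non-constant arithmetic progression of four squares. They become solvable when $N$ is replaced by any congruence subgroup containing it: take $x=1$ and let $y$ be a small square.
\end{example}

\end{document}
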